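\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\Pv}{\mathbf P}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ec}{\mathcal E}
\newcommand{\gf}{\mathfrak g}
\newcommand{\br}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\begin{document}
\title{A scaling limit for the corner growth model\\ with heavy-tailed weights in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\ge1$ we give i.i.d.\ weights on $\Z^{d+1}$ whose last-passage times grow linearly and converge in distribution after centering and scaling. The weights are a light-tailed background plus rare Pareto jumps of index $\alpha$ slightly above $d+1$. On any prescribed compact set of interior directions the shape function is $C^2$ with nondegenerate curvature. The fluctuation exponent is $\chi=(d+2)/(2\alpha-d)$ and the spatial exponent is $(1+\chi)/2$. The limit is a renormalized variational problem on Poisson points, and depends on the background and the direction only through a linear change of scale. The proof is a renormalization argument and uses no exact solvability.
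\end{abstract}

\noindent{\bf Keywords:} Last-passage, heavy tails, scaling limit, curvature, renormalization

\medskip\noindent{\bf MSC:} 60K35, 82B44, 60F05

\section{Introduction}

We obtain a limit law for the fluctuations of a family of corner growth models on $\Z^{d+1}$, $d\ge1$. The weights are i.i.d.\ with tails of order $x^{-\alpha}$, where $\alpha$ lies in an interval $(d+1,\alpha_d)$. Last-passage times over distance $n$ grow linearly, fluctuate on the scale $n^\chi$, and vary with their endpoints on the scale $n^\xi$, where
\begin{equation}\label{exps}
\chi=\frac{d+2}{2\alpha-d},\qquad \xi=\frac{1+\chi}2 .
\end{equation}
The curvature of the limit shape is one of the conclusions. In the plane the weights have finite variance, and can be taken equal to exponential weights outside an arbitrarily sparse set of sites.

Bal\'azs, Cator and Sepp\"al\"ainen \cite{BCS} found the fluctuation exponents of the planar exponential model by coupling. Their stated aim was to develop methods that could eventually handle weights other than exponential and geometric ones. Their proof avoids the combinatorics behind the limit law of Johansson \cite{J}, but it needs Burke's theorem and the ordering of planar paths. For general planar weights, differentiability of the shape function was proved only recently \cite{JRS}.

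Heavy tails are expected to lead to universality classes other than that of the directed landscape \cite{DOV}. The values \eqref{exps} were predicted by Zhang \cite{Z} and Krug \cite{K}; in the plane they should hold for $2<\alpha<5$ \cite{BBP}. Hambly and Martin \cite{HM} found the scaling limit below the critical index $d+1$, where growth is superlinear and the largest weights carry the passage time. Related limits for planar polymers with $\alpha<2$ are in \cite{AL,DZ,BT}. At the critical index the mean has a logarithmic correction, determined by Ganguly, Ginsburg and Nam \cite{GGN} and by Baslingker, Spivak and Vir\'ag \cite{BSV}. Above it, small weights produce the linear growth and an unknown shape function, which in turn sets the price of reaching the large weights.

To our knowledge, Theorem \ref{main} is the first limit law for diverging fluctuations in an interior direction of an i.i.d.\ corner growth model with linear growth, apart from the solvable planar cases. It has two limitations. The constant $\alpha_d$ is not explicit, and the Pareto part of the weights must be sparse. We prove nothing about cube root universality for light tails.

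The proof has two parts. The first concerns paths that collect Poisson points and pay a quadratic energy, a model studied in \cite{BCK,BT,BSV}. Its shear invariance takes the place of Burke's theorem. We show that sums along its maximal paths obey a law of large numbers with error $T^{1-\kappa}$, where $\kappa>0$ \emph{does not degenerate as $\chi\uparrow1$}. For $\chi>1-\kappa$ this error is smaller than the fluctuations. The second part shows that shear invariance, which the lattice lacks, emerges at large scales. We compare the lattice model with a Poisson model, readjust the quadratic energy at each scale, and prove that the relative error decreases.

Several ideas are borrowed. The planting of points in Lemma \ref{scale} is in the spirit of \cite{BK,GM}, and the damping of high frequencies in Theorem \ref{erg}(b) is in the spirit of \cite{D}. The scale-by-scale accounting of energy resembles \cite{OPW,GGN,BSV}. The iteration of quadratic approximations is modeled on large-scale regularity theory \cite{AvL}.

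{\bf Organization of the paper.} Section \ref{s2} states the results. Section \ref{s3} has the basic estimates for the Poisson model and Section \ref{s4} the law of large numbers. Section \ref{s5} constructs the limit and prepares tools for the lattice. One renormalization step is carried out in Section \ref{s6} and iterated in Section \ref{s7}.

{\bf Notation.} We put $\ve=1-\chi$ and note that $\alpha\chi=1+d\xi\le d+1$. A \emph{pair} consists of $z=(t,x)$ and $z'=(t',x')$ in $\R\times\R^d$ with $t<t'$. Its duration is $\tau=t'-t$ and its slope is $v=(x'-x)/\tau$. We write $\br v=1+|v|$, $Q[v]=v\cdot Qv$, and $\|\cdot\|_q$ for the $L^q(\Pv)$ norm. The \emph{length} of a polygon is the length of its projection on $\R^d$. Constants $c,C$ may change from line to line. Expected sums over tuples of Poisson points are computed with the Mecke formula \cite[Theorem 4.4]{LP}.

\section{Results}\label{s2}

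\subsection{The limit}

Take Poisson points $(t,x,w)\in\R\times\R^d\times(0,\infty)$ with intensity $dt\,dx\,\alpha w^{-\alpha-1}dw$. We call $w$ the weight of a point and $w^{1/\chi}$ its \emph{size}. For $0<\delta\le S\le\infty$ let
\begin{equation}\label{Ldef}
L_{\delta,S}(z,z')=\max\Bigl\{\sum_{i=1}^nw_i-\sum_{i=1}^{n+1}\tau_i|v_i|^2\Bigr\}.
\end{equation}
The maximum is over time-ordered sequences $z=z_0,z_1,\dots,z_{n+1}=z'$, $n\ge0$, whose inner points are Poisson points with sizes in $(\delta,S]$. Here $\tau_i,v_i$ belong to the pair $(z_{i-1},z_i)$. The second sum is the \emph{energy}. For $\alpha>d+1$ the maximum diverges as $\delta\to0$.

The two theorems below hold for $\alpha\in(d+1,\alpha_d)$, where $\alpha_d>d+1$ depends only on $d$.

\begin{tm}\label{limit}
There is $\mu\in(0,\infty)$ such that, for every pair, the limit
\[
\Lc(z,z')=\lim_{\delta\to0}\bigl(L_{\delta,\infty}(z,z')-\mu\delta^{-\ve}\tau\bigr)
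\]
exists in $L^1$. The values of $\Lc$ over disjoint time intervals are independent. The law of the field $\Lc+\tau|v|^2$ is invariant under translations and shears, and $\ell^{-\chi}\Lc(\ell t,\ell^\xi x;\ell t',\ell^\xi x')$ has the law of $\Lc$ for each $\ell>0$. Moreover, $\E|\Lc(z,z')|^q<\infty$ for $q>0$ if and only if $q<\alpha-d/2$.
\end{tm}

In particular the marginals of $\Lc$ are neither Gaussian nor Tracy--Widom.

\subsection{The corner growth model}

After a linear change of coordinates, the lattice is $\Z\times\Z^d$ and the admissible steps are $(1,0),(1,e_1),\dots,(1,e_d)$. Their slopes span the simplex $\Delta$ with vertices $0,e_1,\dots,e_d$. Let $G(y,y')$ be the maximal weight of a directed path from $y$ to $y'$, without its last vertex. The shape function is
\[
g(a)=\lim_{n\to\infty}n^{-1}G\bigl(0,(n,\lfloor na\rfloor)\bigr),\qquad a\in\Delta .
\]
It exists and is finite and concave for all the weights below \cite{M}.

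The weights are i.i.d.\ copies of $\omega^0+\omega^1$, with independent terms. The \emph{background} $\omega^0\ge0$ is infinitely divisible, without drift, and has some finite exponential moment. Its own shape function is denoted by $g_0$. The term $\omega^1$ is compound Poisson with jump measure
\begin{equation}\label{jumps}
\varpi\,\alpha w^{-\alpha-1}\mathbf 1\{w>s\}\,dw,\qquad \varpi=\rho s^{\alpha-d-1}.
\end{equation}
Thus $\Pv\{\omega^1\ne0\}\le\rho s^{-d-1}$. The parameters $\rho$ and $s$ stay fixed as $n\to\infty$.

\begin{tm}\label{main}
Let $g_*$ be smooth on the interior of $\Delta$ with negative definite Hessian. Let $\mathcal K\subset\mathcal O$, where $\mathcal K$ is compact and $\mathcal O$ is open and convex with closure in the interior of $\Delta$. For each small enough $\rho>0$ there is $\delta_*>0$ such that the following holds for every background with $\sup_{\mathcal O}|g_0-g_*|\le\delta_*$ and all large enough $s$.

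{\rm(a)} The function $g$ is $C^2$ near $\mathcal K$, with negative definite Hessian.

{\rm(b)} For $a\in\mathcal K$ put $Q=-\frac12D^2g(a)$, $c_a=(\varpi^2/\det Q)^{1/(2\alpha-d)}$ and $B=c_a^{1/2}Q^{-1/2}$. For $z=(t,x)$ let $z_n=\lfloor(nt,\,nta+n^\xi Bx)\rfloor$. Then, in the sense of finite-dimensional distributions,
\[
\frac{G(z_n,z'_n)-n(t'-t)g(a)-n^\xi\nabla g(a)\cdot B(x'-x)}{c_an^\chi}\ \Longrightarrow\ \Lc(z,z').
\]
\end{tm}

No smoothness of $g_0$ is assumed. This is what gives examples in all dimensions.

\begin{cor}\label{examples}
Let $\mathcal K$ be any compact subset of the interior of $\Delta$. For $d=1$, conclusions {\rm(a)} and {\rm(b)} hold with an exponential or geometric background, for small $\rho$ and large $s$. For every $d\ge1$ they hold with the background $q^{-1/(d+1)}\,\mathrm{Poisson}(q)$, if $\rho$, then $q$, and then $1/s$ are small enough.
\end{cor}

\section{Preliminaries}\label{s3}

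In Sections \ref{s3} and \ref{s4} we assume $3/4\le\chi<1$, and constants depend only on $d$ unless indicated.

The \emph{Galilean maps} $\gf(t,x)=(t+t_0,x+ht+x_0)$ preserve the law of the points, take maximizers to maximizers, and leave the \emph{gain} $L+\tau|v|^2$ unchanged. So it is enough to study $L(T)=L((0,0),(T,0))$. The dilation $(t,x,w)\mapsto(t/\ell,x/\ell^\xi,w/\ell^\chi)$ also preserves the law. It divides sizes by $\ell$ and passage times by $\ell^\chi$. By superadditivity, $\mu_{\delta,S}=\lim\E L_{\delta,S}(T)/T=\sup\E L_{\delta,S}(T)/T$.

We use two first moment bounds. For Poisson points of intensity $\nu$, the probability that some polygon from the origin, of duration at most $\tau$ and length at most $\lambda$, visits $k$ points is at most
\begin{equation}\label{count}
(C\nu\tau\lambda^d/k^{d+1})^k .
\end{equation}
Gaussian integration over time-ordered sequences from $(0,0)$ to $(T,0)$ gives
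\begin{equation}\label{gauss}
\sum_{n\ge0}A^n\!\int e^{-\text{energy}/2}\,dz_1\cdots dz_n\le\sum_{n\ge0}A^n(CT/n)^{n(1+d/2)}\le e^{C(A)T}.
\end{equation}
For fixed endpoints and large $\lambda$, almost surely no weight within distance $\lambda$ exceeds $\lambda$, while a polygon of length $\lambda$ visits $o(\lambda)$ points and has energy at least $\lambda^2/T$. Hence \eqref{Ldef} has a maximizer, the \emph{geodesic}. It is a.s.\ unique because the positions have densities.

A point is \emph{$\ell$-heavy} if its size exceeds $\ell$. The $N_\ell$ such points on a geodesic form its \emph{$\ell$-skeleton} and cut it into \emph{$\ell$-pieces}. The geodesic is \emph{$\ell$-light} if $N_\ell=0$. Each piece is an $\ell$-light geodesic between its endpoints. A \emph{functional} $F(z,z')$ is a function of a pair and of the points with times in $(t,t')$. It may also use, in that time interval, an independent homogeneous marked Poisson process that $L$ ignores. We write $\Sigma_\ell F$ for the sum of $F$ over the $\ell$-pieces. The level $\ell$ is omitted when it equals 1.

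\begin{lm}\label{skel}
Suppose $K\ge1$ and $\|L_{\delta,1}(\tau)-\mu_{\delta,1}\tau\|_{4d}\le K(1+\tau)$ for all $\tau$. Let $F\ge0$ be a functional with $\|F\|_2\le f(\tau)$. Then for the geodesic of $L_{\delta,S}(T)$ and $n\ge1$,
\[
\E\Bigl[\prod_{\rm pieces}F;\,N=n\Bigr]\le\Bigl(\frac{CKT}n\Bigl(1+\frac Tn\Bigr)\Bigr)^{nd/2}\int_{\tau_1+\dots+\tau_{n+1}=T}\prod_{i=1}^{n+1}f(\tau_i)\,d\tau_1\cdots d\tau_n .
\]
\end{lm}
\begin{proof}
Write $L^\circ=L_{\delta,1}$ and $\bar\tau_i=\tau_i+\tau_{i+1}$. If $z_1,\dots,z_n$ is the skeleton, then $L^\circ(z_{i-1},z_i)+w_i+L^\circ(z_i,z_{i+1})\ge L^\circ(z_{i-1},z_{i+1})$. With $y_i=v_{i+1}-v_i$ this says
\[
\tau_i\tau_{i+1}|y_i|^2/\bar\tau_i\le w_i+Y_i,
\]
where $Y_i$ is a signed sum of three centered gains. For deterministic $z_i,w_i$, the right side has $L^{4d}$ norm at most $b_i=4Kw_i(1+\bar\tau_i)$. These events are independent for even $i$, and also for odd $i$. By H\"older's and Markov's inequalities, the integrand in the Mecke formula is at most
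\[
\prod_if(\tau_i)\prod_i\min\Bigl\{1,\frac{b_i\bar\tau_i}{\tau_i\tau_{i+1}|y_i|^2}\Bigr\}^d .
\]
A tridiagonal determinant gives $dx_1\cdots dx_n=(T^{-1}\prod\tau_i)^d\,dy_1\cdots dy_n$. So the spatial integral of the second product is at most $(\tau_1\tau_{n+1}/T^2)^{d/2}\prod C(b_i\bar\tau_i)^{d/2}$. Integrate over $w_i>1$, and use $\sum\bar\tau_i\le2T$ and the arithmetic-geometric mean inequality.
\end{proof}

The next bound is uniform in $\delta$, although $\mu_{\delta,1}\to\infty$ as $\delta\to0$.

\begin{pr}\label{apriori}
For $\delta\le S\le1$, $L=L_{\delta,S}(T)$ and $|\lambda|\le1/2$,
\[
0\le\mu_{\delta,S}T-\E L\le C(1+T)^{3/5},\qquad \log\E e^{\lambda(L-\E L)}\le C\lambda^2(1+T).
\]
\end{pr}
\begin{proof}
Fix $\delta_0>0$ and consider all models with $\delta_0\le\delta\le S\le1$. Let $K\ge1$ be the least constant with $\|L(T)-\mu T\|_{4d}\le K(1+T)$ for all of them. It is finite by \eqref{gauss}. The deficit $e(T)=\mu T-\E L(T)$ is nonnegative and subadditive. Let $\bar e$ be its supremum over these models and $T\le1$. Put $\theta=d/(d+2)$.

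\emph{Concentration.} Lemma \ref{skel} with $F=1$ and a dilation give $\Pv\{N_\ell=n\}\le e^{-2n}$ for $\ell\le1$ and $n\ge CK^\theta T/\ell$. Thus $\log\E e^{N_\ell}\le1+CK^\theta T/\ell$. Let $W$ be the sum of the squared weights on the geodesic. Then $W/2\le\sum_{k\ge1}3\cdot4^{-k}N_{2^{-k/\chi}}$, so $\log\E e^{W/2}\le1+CK^\theta T$ by H\"older's inequality.

Wu's inequality \cite{W} bounds the entropy of a positive Poisson functional $X$ by $\E\int(X_z\log(X_z/X)-X_z+X)$, where $X_z$ is its value after adding $z$ and the integral is against the intensity. Deleting a point lowers $L$ by at most its weight, and only if it is on the geodesic. The Mecke formula and the entropy inequality therefore give
\[
\operatorname{Ent}(e^{\lambda L})\le\lambda^2\E[We^{\lambda L}]\le2\lambda^2\bigl(\operatorname{Ent}(e^{\lambda L})+\E e^{\lambda L}\log\E e^{W/2}\bigr).
\]
Integrating this differential inequality yields
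\begin{equation}\label{conc}
\log\E e^{\lambda(L-\E L)}\le CK^\theta\lambda^2(1+T),\qquad|\lambda|\le1/2 .
\end{equation}
In particular $K\le\bar e+CK^\theta$.

\emph{The mean.} We use a block argument of the type in \cite{A}. For $T\ge1$ let $X$ be the supremum of the gain from $(0,x)$ to $(T,x')$ over $x,x'\in[0,1]^d$. Extending paths by one unit of time at each end shows
\[
X+2\E L(1)-C\le\E\bigl[L((-1,0),(T+1,0))\,\big|\,\text{points with times in }(0,T)\bigr].
\]
Cut the geodesic of $L(nT)$ at multiples of $T$ and sum over the unit cubes containing the cuts. By shear invariance,
\[
e^{\lambda\E L(nT)}\le\E e^{\lambda L(nT)}\le\bigl(C(T/\lambda)^{d/2}\,\E e^{\lambda X}\bigr)^n .
\]
Take $\lambda=T^{-1/2}/2$, let $n\to\infty$, and use Jensen's inequality and \eqref{conc}. We get $e(T+2)\le2e(1)+CK^\theta\sqrt T\log(2T)$. Hence for all $T>0$,
\begin{equation}\label{def}
e(T)\le3\bar e+CK^\theta(1+T)^{3/5}.
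\end{equation}
Now delete the weights above $1/6$. This lowers $\mu$ by at most $CK^\theta$, by the bound on $N_\ell$. After a dilation, \eqref{def} bounds the deficit of the remaining model at times $T\le1$ by $\bar e/2+CK^\theta$. So $\bar e\le\bar e/2+CK^\theta$, whence $K\le CK^\theta$. Thus $K$ and $\bar e$ are bounded independently of $\delta_0$.
\end{proof}

\begin{cor}\label{sk}
The following hold for all $\delta,S,\ell,T$.

{\rm(a)} If $F\ge0$ and $\E[e^F;\,\text{the geodesic is $\ell$-light}]\le e^{1+\tau/\ell}$ for all pairs, then $\E\exp(\frac12\Sigma_\ell F)\le e^{C(1+T/\ell)}$.

{\rm(b)} Let $F$ be an indicator with $\E F\le\zeta<1$ for all durations outside a set of measure $\zeta\ell$. Then $\E[\zeta^{-\Sigma_\ell F/2};N_\ell\ge1]\le e^{C(1+T/\ell)}$.

{\rm(c)} $\E N_\ell\le CT/\ell$, and $\E N_\ell^q\le C(q)(T/\ell)^{1+d/2}$ for $T\le\ell$.

{\rm(d)} The energy of the $1$-skeleton is at most its total weight plus a variable $Y$ with $\E e^{cY}\le e^{1+T}$.
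\end{cor}
\begin{proof}
Take $\ell=1$. Lemma \ref{skel} now holds with $K=C$, and summing over $n$ gives (a) and (c). For (b), let $\mathcal X$ be the exceptional set and apply the lemma to $\zeta^{-F/2}$. Omitting the smallest factor and squaring the others,
\[
\prod_if(\tau_i)\le2^{n+1}\sum_j\prod_{i\ne j}\bigl(1+\zeta^{-1}\mathbf 1_{\mathcal X}(\tau_i)\bigr).
\]
The integral of this is at most $2^{n+1}(n+1)(T+n)^n/n!$, and we sum over $n$ again. For (d), compare the geodesic with that of $L_{\delta,1}$. One can take $Y=\Sigma|E|+|E(T)|$, where $E$ is the gain of $L_{\delta,1}$ minus $\mu_{\delta,1}\tau$. Apply (a) and Proposition \ref{apriori}.
\end{proof}

\begin{lm}\label{gain}
There are $S_0\ge2$ and $c>0$ with $\mu_{\delta,S_0\ell}-\mu_{\delta,\ell}\ge c\ell^{-\ve}$ for $\ell\ge\delta$.
\end{lm}
\begin{proof}
Take $\ell=1$ and $S_0=2T$. With probability at least $c$ there is a point of size in $(T,2T]$ with $T/3\le t\le2T/3$ and $|x|\le T^\xi/4$. Visiting it costs energy at most $T^\chi/2$. Join it to the endpoints by geodesics of $L_{\delta,1}$. Then $\E L_{\delta,2T}(T)\ge\mu_{\delta,1}T+cT^{3/4}-CT^{3/5}$. Choose $T$ large.
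\end{proof}

\section{A law of large numbers along geodesics}\label{s4}

Let $\pi$ be a continuous orthogonal representation of the Galilean group on a separable Hilbert space. A functional with values in that space is \emph{covariant} if applying $\gf$ to the pair and to all points multiplies it by $\pi(\gf)$. It is \emph{invariant} if $\pi$ is trivial. Let $\gf_M$ be the random Galilean map with $(t_0,x_0,h)$ uniform on $[0,M]\times[0,M^\xi]^d\times[0,M^{-\ve/2}]^d$.

\begin{tm}\label{erg}
There is $\kappa=\kappa(d)\in(0,1/4]$ such that the following holds when $\ve\le\kappa$. Let $\delta\le1\le\ell\le S$, and let $F$ be covariant with $\E e^{|F|}\le e^{1+\tau}$. Then
\begin{equation}\label{ergeq}
\E\exp\frac{|\Sigma F(T)-aT|}{C\ell^{1-\kappa}}\le e^{1+T/\ell}\qquad\text{for all }T>0
\end{equation}
in each of the following cases.

{\rm(a)} $F$ is invariant. Here $a$ is a suitable constant, independent of $\ell$, with $|a|\le C$.

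{\rm(b)} $\|\E\pi(\gf_M)\|\le1/2$ for all $M\in[1,\ell]$. Here $a=0$.
\end{tm}

Say that the sum has \emph{error $e$ and drift $a$ at level $\ell$} if, for all $T$,
\[
\E\bigl[e^{|\Sigma F(T)-aT|/e};\ \text{the geodesic is $\ell$-light}\bigr]\le\exp(1+T/\ell).
\]

\begin{pr}\label{contr}
There is $M_1=M_1(d)\ge16$ with the following property. Suppose $M_1^\ve\le2$, $\ell\ge1$ and $M_1\ell\le S$. Error $e$ and drift $a$ at level $\ell$ imply error $eM/2$ and drift $a'$ at level $M\ell$, for some $M\in[2,M_1]$ and $|a'-a|\le Ce/\ell$. In case {\rm(b)} we assume $a=0$ and the bound on $\pi$ up to $M_1\ell$, and obtain $a'=0$.
\end{pr}

\begin{proof}[Proof of Theorem \ref{erg}]
Let $\kappa=\log2/\log M_1$. Start with error 1 and drift 0 at level 1, and iterate as long as the proposition applies. This gives levels $\ell_k\le M_1^k$, errors $2^{-k}\ell_k\le\ell_k^{1-\kappa}$, and drifts with $|a_{k+1}-a_k|\le C2^{-k}$. Let $a$ be the last or the limiting drift. Choose $\ell_k\in[\ell/M_1,\ell]$, and apply Corollary \ref{sk}(a) at level $\ell_k$ and then Jensen's inequality.
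\end{proof}

To prove the proposition, dilate $\ell$ to 1. Let $B(z,z')$ be the sum along the geodesic from $z$ to $z'$, with the drift subtracted, divided by $e$. It is covariant, and additive over the pieces of any level at least 1. By Corollary \ref{sk}(a),
\begin{equation}\label{crude}
\E e^{|B(T)|/2}\le\E e^{\Sigma|B|/2}\le e^{C_1(1+T)}.
\end{equation}

\begin{lm}\label{scale}
For each $\zeta\in(0,1/2)$ there is $M_1(\zeta)$ with the following property. If $M_1^\ve\le2$ and $M_1\le S$, there are $M\in[\zeta^{-2},M_1]$ and $|b|\le C$ such that
\[
\Pv\{|B(\tau)-b\tau|>\zeta\tau\}\le\zeta
\]
for all $\tau\le M/\zeta$ outside a set of measure $2\zeta M$. In case {\rm(b)}, $b=0$.
\end{lm}
\begin{proof}
A \emph{test pair} is the image under $\gf_M$ of $((0,0),(\tau,0))$, with $\tau$ independent and uniform on $[\zeta M,M/\zeta]$. Let $Y=B/\tau$ for a test pair, and let $Y'$ be an independent copy. By \eqref{crude}, $\E|Y|^2\le C$. It suffices to find $M$ with
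\begin{equation}\label{close}
\Pv\{|Y-Y'|>\vartheta\}\le\vartheta,
\end{equation}
where $\vartheta=\vartheta(\zeta)$ is small. Indeed, then $\E|Y-b|\le C\sqrt\vartheta$ for some $|b|\le C$. In case (b) we have $|\E Y|\le\frac12\E|Y|$, so $|b|\le C\sqrt\vartheta$ and $b$ can be replaced by 0. Markov's inequality gives the lemma once $C\sqrt\vartheta\le\zeta^4$.

Suppose \eqref{close} fails for all $M\in[\zeta^{-2},T]$, where $T=M_1=S_0^J$. We show that $J$ is bounded in terms of $\zeta$. For the geodesic of $L(T)$ put
\[
A_\ell=\E\,\Sigma_\ell\sqrt{\tau^2+|B|^2}.
\]
This is nonincreasing in $\ell\ge1$ by the triangle inequality, and $A_1\le CT$.

\emph{Many levels carry many points.} Lemma \ref{gain} and $T^\ve\le2$ give $\mu_{\delta,T}-\mu_{\delta,1}\ge cJ$. By Proposition \ref{apriori} at scale $T$, the expected weight of the 1-skeleton is at least $(cJ-C)T$. Points of size above $T$ contribute at most $CT$, by Corollary \ref{sk}(c). Hence $\sum_{j<J}S_0^{j+1}\E N_{S_0^j}\ge(cJ-C)T$, and each term is at most $CT$. So for large $J$, at least $cJ$ of the levels $\ell=S_0^j$ satisfy $\E N_\ell\ge cT/\ell$. We show that there is $S_2=S_2(\zeta)$ such that each of these levels in $[S_2,T/S_2]$ satisfies
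\begin{equation}\label{drop}
A_\ell-A_{S_2\ell}\ge c(\zeta)T .
\end{equation}
Summing over well separated levels then bounds $J$.

\emph{Kinks.} Fix such an $\ell$ and let $M=\ell/S_1$, with $S_1=S_1(\zeta)$ large. Call four time-ordered points a \emph{kink} if the three geodesics between them are $\ell$-light, the two outer ones have durations in $[\zeta M,M/\zeta]$, and their values of $B/\tau$ have norms at most $C/\vartheta$ and differ by more than $\vartheta$. This notion is Galilean invariant.

Consider a pair of duration $u\in[r\ell,\ell/r]$, mapped to $((0,0),(u,0))$. Here $r$ is a small constant. Choose $t$ uniformly in $[u/4,u/2]$, and shift two independent test pairs in time by $t$ and $t+3M/\zeta$. The resulting quadruple lies in a time window of length $5M/\zeta$. It is a kink with probability at least $\vartheta/2$, by the failure of \eqref{close} and Corollary \ref{sk}(c). Disjoint windows are independent. So the conditional probability of a kink given the environment has variance at most $C/(\zeta rS_1)$.

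Define the \emph{cost} of a quadruple as the loss in $L_{\delta,\ell}(u)$ from forcing the path through it. Its mean is at most $C(\zeta,r,S_1)\ell^\chi$ by Proposition \ref{apriori}. Call the pair \emph{good} if, given the environment, the quadruple is a kink of cost less than $W\ell^\chi$ with probability at least $\vartheta/8$. For $S_1$ and then $W\ge1$ large, the pair is good with probability at least $1-r$.

At most $rT/\ell$ of the $\ell$-pieces are longer than $\ell/r$. By Corollary \ref{sk}(b), the expected number on $\{N_\ell\ge1\}$ of other pieces that are too short or not good is at most $CT/(\ell\log(1/r))$. Fix $r$ so small that the expected number of good pieces is at least $cT/\ell$.

\emph{Planting.} Take a kink of cost less than $W\ell^\chi$ in a good piece, and add points with weights in $(W\ell^\chi,2W\ell^\chi]$ at its four vertices. Omitting any of them loses more than the cost. So all four lie on the new geodesic, and they are consecutive in its $\ell$-skeleton. After dilating $\ell$ to 1, the random quadruple has density at most $C(\zeta)$. By the Mecke formula, the expected number of kinks formed by four consecutive skeleton points with such weights is at least $c(\zeta)T/\ell$.

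Take $S_2\ge S_1\zeta^{-2}$ with $S_2^{3/4}\ge2W$. Each of these kinks lies inside one $S_2\ell$-piece. Let $y_i=(\tau_i,B_i)$ for the $\ell$-pieces in that piece, and let $e$ be the unit vector along $\sum y_i$. Then $\sum|y_i|-|\sum y_i|=\sum(|y_i|-y_i\cdot e)$ has nonnegative terms. The two outer pieces of a kink contribute at least $|y|+|y'|-|y+y'|\ge c(\zeta)\ell$, and each piece is used at most twice. This proves \eqref{drop}.
\end{proof}

\begin{lm}\label{gaps}
Given $A$, there are $r\in(0,1)$ and $R\ge1$ such that the following holds for $1/r\le M\le S$. Let $D$ be the total duration of the $rM$-pieces longer than $RM$, or $D=T$ if $N_{rM}=0$. Then
\[
\E[e^{AD/M};\,\text{the geodesic is $M$-light}]\le e^{C(1+T/M)},
\]
with $C$ independent of $A$.
\end{lm}
\begin{proof}
Dilate $M$ to 1, and let $R=\log(1/r)$ and $m=\mu_{\delta,1}-\mu_{\delta,r}$. By Lemma \ref{gain}, $m\to\infty$ as $r\to0$, uniformly in $\delta\le r$ and $\chi$. Cut the geodesic at the $n\le2T/R$ Poisson endpoints of the pieces counted in $D$. Bound these pieces by $L_{\delta,r}$ and the remaining stretches by $L_{\delta,1}$. The cut points have weights at most 1 and intensity at most $r^{-d-1}$, and $r^{-(d+1)n}\le e^{CT}$. Sum over the cuts and over the two types of each stretch. Proposition \ref{apriori} and \eqref{gauss} give
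\[
\E\bigl[\exp\tfrac12(L_{\delta,1}(T)-\mu_{\delta,1}T+mD);\ \text{light}\bigr]\le e^{C(1+T)}.
\]
Cauchy--Schwarz and the lower tail in Proposition \ref{apriori} give the claim with $A=m/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{contr}]
We choose a large $\lambda$, then $r,R$ from Lemma \ref{gaps}, then a small $\zeta\le\min(1/\lambda,1/R)$, and take $M,b$ from Lemma \ref{scale}. Let $N^*$ count the $rM$-pieces with $\tau\le RM$ and $|B-b\tau|>\zeta\tau$, with $N^*=0$ if $N_{rM}=0$. Let $X=(|B|-2C_1\tau)^+$. Then
\[
|B(T)-bT|\le T/\lambda+C_2D+C_2RMN^*+\Sigma_{rM}X ,
\]
where $C_2$ bounds $2C_1+|b|$. By \eqref{crude}, $\E e^{X/2}\le C$. Corollary \ref{sk} and Jensen's inequality show that
\[
\E\exp(cr\Sigma_{rM}X)\quad\text{and}\quad\E\exp\Bigl(\frac r2\log\frac r{2\zeta}\cdot N^*\Bigr)
\]
are at most $e^{C(1+T/M)}$. Take $A=3C_2\lambda$ in Lemma \ref{gaps}. For $\zeta$ small, and hence $M$ large, H\"older's inequality gives
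\[
\E[e^{\lambda|B(T)-bT|/M};\ \text{$M$-light}]\le e^{C_3(1+T/M)},
\]
with $C_3\ge1$ independent of $\lambda$. Choose $\lambda=2C_3$ and apply Jensen's inequality with the power $1/C_3$.
\end{proof}

\section{The limit and further Poisson estimates}\label{s5}

From now on $\ve<\kappa$, and constants may depend on $\alpha$.

\begin{proof}[Proof of Theorem \ref{limit}]
By Corollary \ref{sk}(c), $\mu_{\delta,\infty}-\mu_{\delta,1}\le C\sum_{j\ge0}2^{-j\ve}$ for $\delta\le1$. By dilation, $\mu_{\delta,\infty}=\mu\delta^{-\ve}$ with $0<\mu<\infty$.

Let $\delta\in[1/2,1]$, and multiply the weights of the points of size at most 1 by $\theta\in(0,1]$, keeping their sizes. Sections \ref{s3} and \ref{s4} use only upper bounds on these weights, so they apply uniformly in $\theta$. The passage time is convex in $\theta$. Its derivative is $\Sigma F$, where $F$ is the original weight collected inside a piece. As $F\le N_{1/2}$, Theorem \ref{erg}(a) applies to $cF$. Take $\ell=T\ge1$ and integrate over $\theta$:
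\[
\|L_{\delta,\infty}(T)-L_{1,\infty}(T)-aT\|_q\le C(q)T^{1-\kappa}.
\]
Letting $T\to\infty$ identifies $a=\mu_{\delta,\infty}-\mu_{1,\infty}$. After a dilation, the centered passage times with cutoffs $\delta\le\tau$ and $\delta'\in[\delta/2,\delta]$ differ by at most $C(q)\tau^{1-\kappa}\delta^{\kappa-\ve}$ in $L^q$. This proves convergence. Independence and the symmetries pass to the limit.

For the moments take $\tau=1$. The difference $\Lc-L_{1,\infty}$ has all moments. By Corollary \ref{sk}(c), $\|L_{1,\infty}\|_q\le C\sum_j2^{j\chi-j(1+d/2)/q}$, which is finite for $1\le q<\alpha-d/2$. Conversely, with probability at least $cy^{d/2-\alpha}$ there is a point of weight above $3y$ with $t\in[1/3,2/3]$ and $|x|\le\sqrt y/3$. Joining it to the endpoints by geodesics of $L_{\delta,1}$ gives $\Pv\{\Lc\ge y\}\ge cy^{d/2-\alpha}$ for large $y$.
\end{proof}

Let $L^Q$ be the model with energy $\sum\tau_iQ[v_i]$, where $Q$ lies in a compact convex set of positive definite matrices. A volume preserving map $(t,x)\mapsto(c_Qt,Ax)$, with $c_Q=(\det Q)^{-1/(d+2)}$, turns it into the model above. So all our estimates hold for $L^Q$ with the same exponents, and $\mu^Q_{\delta,S}=c_Q\mu_{\delta,S}$. For $\delta\le1$ define the invariant functional
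\[
E^Q=L^Q_{\delta,1}+\tau Q[v]-\mu^Q_{\delta,\infty}\tau .
\]

\begin{lm}\label{lip}
$\|E^Q-E^{Q'}\|_q\le C(q)|Q-Q'|(1+\tau)$, uniformly in $\delta\le1$.
\end{lm}
\begin{proof}
Take $v=0$, and let $V_\ell(t)$ be the slope of the $\ell$-piece at time $t$. The derivative of $L^Q_{\delta,1}$ in $Q$ is minus the integral of the tensor square of the slope of the geodesic. By orthogonality this integral is $\sum_{j\ge0}\int(V_{2^{-j-1}}-V_{2^{-j}})^{\otimes2}dt$. The $j$th term is a sum over $2^{-j}$-pieces of an invariant functional. After dilation and division by $C2^{-j\chi}$, this functional satisfies the hypothesis of Theorem \ref{erg}, by Corollary \ref{sk}(a),(d). So the term is within $C2^{-j(\kappa-\ve)}(1+\tau)$ of a constant times $\tau$, in $L^q$. Sum over $j$ and integrate from $Q$ to $Q'$. Letting $\tau\to\infty$ identifies the resulting constant as $\mu^{Q'}_{\delta,1}-\mu^Q_{\delta,1}+O(|Q-Q'|)$. Finally, $c_Q(\mu_{\delta,\infty}-\mu_{\delta,1})$ is Lipschitz in $Q$.
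\end{proof}

The remaining estimates involve a large parameter $\Theta$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(\Theta^{-A})$ for every $A$. We write $X\prec Y$ if $X\le(\log\Theta)^CY$, w.o.p.\ when the quantities are random. By the Mecke formula, such a bound for each fixed pair holds simultaneously for all pairs of heavy points in a region of polynomial size. Put
\[
[F]_q=\sup\{\|F(z,z')\|_q:\tau\le\log^2\Theta\}.
\]
Whenever we estimate an $L^q$ norm below, the variables involved have $L^{4q}$ norms bounded by a power of $\Theta$. The failure of a w.o.p.\ event then contributes $O(\Theta^{-A})$, and we omit such terms.

\begin{lm}\label{wop}
Let $\delta\le1$, $S_0\le S\le\Theta$, $T\le\Theta$, $r=2d+1$ and $q\ge4d+4$. The geodesic of $L_{\delta,S}(T)$ has the following properties.

{\rm(a)} W.o.p.\ it has $\prec1+T$ pieces, all of duration at most $\log^2\Theta$. Its skeleton has energy and length $\prec S+T$. For $x\ge1$, the number of pieces with slope above $x$ is $\prec1+(S+T)x^{-1/r}$.

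{\rm(b)} For any functional, $\Sigma|F|\prec(1+T)[F]_r+\max_{\rm pieces}|F|$, and
\[
\bigl\|\Sigma|F|\bigr\|_q\prec(1+T)[F]_r+(S+T)^{1/2}[F]_q .
\]

{\rm(c)} If $F$ is invariant and $[F]_q\le1$, then $\|\Sigma F-aT\|_q\prec S^{-\kappa/2}(S+T)$ for some $|a|\prec1$ that does not depend on $T$.

{\rm(d)} If $\gamma_0>0$ is small in terms of $d$ and $q$, and $1\le\ell\le S/S_0$, then
\[
\Bigl\|\int_0^T|V_\ell|^{2+\gamma_0}dt\Bigr\|_q\prec\ell^{-\ve(1+\gamma_0/2)}S(1+T/S)^2 .
\]
\end{lm}
\begin{proof}
Corollary \ref{sk}(a) gives $N_\ell\prec1+T/\ell$. So the skeleton has weight $\prec S+T$. Corollary \ref{sk}(d) bounds its energy, and Cauchy--Schwarz its length. On a piece, $L_{\delta,S_0}=L_{\delta,1}$. For a fixed pair this has probability at most $Ce^{-c\tau}$, by Proposition \ref{apriori} and Lemma \ref{gain}. This bounds the durations.

Next we count as for greedy lattice animals \cite{CGGK}. Mark pairs by an indicator functional of mean at most $y$. As in \eqref{count}, the expected number of $k$-tuples of disjoint marked pairs of heavy points, of durations at most $\log^2\Theta$, on a polygon of length $\prec S+T$, is at most $((\log\Theta)^Cy((S+T)/k)^r)^k$. So there are $\prec1+(S+T)y^{1/r}$ marked pieces. The same count applies to pieces of duration below $y$. A piece with slope above $x$ has duration below $1/x$ or energy above $cx$, which completes (a).

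Mark the pairs with $|F|>2^j[F]_r$ and sum over $j$. This gives the first bound in (b) with $S+T$ in place of $1+T$. If $S_0\le T<S$, first cut at the $\prec1$ points of size above $T$, and use the bound with $S=T$ between them. If $T<S_0$, there are only $\prec1$ pieces. For the second bound, the maximum is over a set of pairs of expected cardinality $\prec(S+T)^{2d+2}$.

For (c), apply Theorem \ref{erg}(a) with $\ell=S$ to $S^{-\kappa/2}F\mathbf 1\{|F|\le S^{\kappa/2}\}$. The rest of $F$ has $[\,\cdot\,]_r\le S^{-\kappa/2}$ and is handled by (b). The bound on $a$ follows from (b) with $T=S$.

For (d) we may dilate $\ell$ to 1. Suppose first that $S\le S_0^2$. The integral vanishes if $N=0$. Otherwise it is at most $C\Ec^{1+\gamma_0/2}\tau_{\min}^{-\gamma_0/2}$, where $\Ec$ is the energy of the skeleton and $\tau_{\min}$ is the shortest duration of a piece. All norms of $\Ec$ are $O(1+T)$. So the skeleton stays within distance $(1+T)y^{-1/r}$ except with probability $Cy^{1/r}$. Counting pairs there gives $\Pv\{N\ge1,\tau_{\min}<y\}\le C(1+T)^ry^{1/r}$. For small $\gamma_0$, the $L^{4q}$ norm of the integral is thus at most $C(1+T)^2$.

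In general choose levels $1=\ell_0<\dots<\ell_J=S$ with ratios in $[S_0,S_0^2]$. Then $|V_1|^{2+\gamma_0}\le J^2\sum_j|V_{\ell_{j-1}}-V_{\ell_j}|^{2+\gamma_0}$. The integral of the $j$th term is a sum over $\ell_j$-pieces of a functional of norm at most $C\ell_j(1+\tau/\ell_j)^2$. Use (b) for $j<J$. For $j=J$ there is only one piece.
\end{proof}

\section{One renormalization step}\label{s6}

\subsection{The induction hypothesis}

Realize $\omega^0$ and $\omega^1$ as the total weights, in the unit cells of $\R\times\R^d$, of two independent homogeneous marked Poisson processes. Define $\Theta_0$ by $\rho=\Theta_0^{-d-2}$. At \emph{stage} $\ell\ge1$ we measure time, space and weight in the units
\[
\Theta_0^2s\ell,\qquad\Theta_0s\ell^\xi,\qquad s\ell^\chi .
\]
In these units the jumps \eqref{jumps} are exactly the points of Section \ref{s2} with size above $\delta=1/\ell$. Slopes are multiplied by $\Theta=\Theta_0\ell^{\ve/2}$, and a shape function $g$ becomes $\Theta^2g(\cdot/\Theta)$.

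For a pair $(z,z')$, a lattice path from the cell of $z$ to the cell of $z'$ collects the points in its cells with times in $(t,t')$. Let $H_S(z,z')$ be the maximal weight collected from the background and from the jumps of size at most $S$. It is a superadditive functional, periodic under lattice translations, and $H_\infty=G$ at lattice points. For a quadratic polynomial $P$ with Hessian $-2Q$ put
\[
R_S^P=\tau P(v)+L^Q_{\delta,S}+\tau Q[v]-\mu^Q_{\delta,\infty}\tau .
\]
Thus $R_1^P=\tau P(v)+E^Q$. For $S>1$, both $H_S$ and $R_S^P$ are obtained by maximizing, over sequences of points with sizes in $(1,S]$, their weight plus the sum of $H_1$ or $R_1^P$ between them.

We fix parameters
\[
1\gg1/p\gg\sigma\gg\gamma_0\gg\gamma\gg c_1\gg c_2\gg c_3\gg c_4\gg\ve,
\]
each small enough in terms of $d$ and the preceding ones. The last condition defines $\alpha_d$. Set
\[
\eta=\Theta^{-\gamma/4},\quad M=\eta^{-\sigma},\quad\Lambda=M^{c_2/2},\quad\tau_*=\eta^{4p},\quad V_*=\eta^{-8p}.
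\]
Then $V_*\le\Theta^{1/4}$ and $V_*^{\gamma_0}\le M^{1/100}$. Implied constants in exponents such as $M^{O(1)}$ depend only on $d$. All statements are for $\Theta$ above a threshold that depends only on $\alpha,d,g_*,\mathcal O$.

The unit of weight exceeds $\Theta^{1/\ve}$ by a factor that tends to infinity with $s$, uniformly in $\ell$. So for large $s$ the following hold at all stages.
\begin{itemize}
\item Cells have sides at most $\Theta^{-1/\ve}$.
\item Background passage times of duration at most $\Theta$ have $L^{8p}$ norm at most $\Theta^4$. This follows from the shape theorem, since the nonnegative concave function $g_0$ is bounded in terms of $g_*$.
\item Outside an event of probability $e^{-\Theta}$, the squared background weights on each lattice path within distance $\Theta^4$ of the origin sum to at most $\Theta^{-1/(4\ve)}(1+\tau)$. To see this, bound the sum by the largest weight times the total, and use the exponential moment.
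\end{itemize}

\medskip\noindent{\bf Hypothesis (I).} \emph{There are an open convex set $U\subset\Theta\mathcal O$ and $b\in C^2(U)$ with $|D^2b(v)-D^2b(v')|\le\eta|v-v'|^\gamma$, such that
\[
\|H_1-R_1^{J_vb}\|_p\le\eta(1+\tau)^2
\]
for all pairs with slope $v\in U$ and duration $\tau\in[\tau_*,\Lambda]$. Here $J_vb$ is the quadratic Taylor polynomial of $b$ at $v$. Also, $\Theta^{-2}b(\Theta\,\cdot)$ lies in a fixed small $C^2$ neighborhood of $g_*$, so that $Q(v)=-\frac12D^2b(v)$ is uniformly positive definite.}

\begin{pr}\label{step}
Assume {\rm(I)}, and let $U$ contain the ball of radius $2V_*$ around $a$. There is a quadratic polynomial $P_a$, whose coefficients around $a$ differ from those of $J_ab$ by at most $\eta M^{4c_1\ve}$, such that
\[
\|H_M-R_M^{P_a}\|_p\le\eta M^{1+4c_1\ve}(1+T/M)^2\bigl(M^{-\ve/2+2c_2\ve}+|v-a|\bigr)^{2+\gamma}
\]
for all pairs with $|v-a|\le3$ and duration $T\in[\tau_*,M^{1+c_2}]$.
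\end{pr}

The rest of the section proves this. We \emph{normalize at $a$}: shear the coordinates so that $a=0$, and subtract from all passage times the linear function $\tau(b(0)+\nabla b(0)\cdot v)$. Then $b(v)\le-c|v|^2$, and $P=J_0b=-Q[\,\cdot\,]$ with $Q=Q(0)$. We write $R_S=R_S^P$.

\subsection{Bounds for all lattice paths}

Hypothesis (I) concerns fixed pairs with restricted slopes. The next lemma controls all paths. The \emph{value} of a path is the weight it collects from the background and from the points of size at most 1, minus the linear function. Put $\Xi=\Lambda^{1/2}$ and $m=\mu^Q_{\delta,1}-\mu^Q_{\delta,\infty}$.

\begin{lm}\label{paths}
Assume {\rm(I)} and that $U$ contains the ball of radius $V_*$ around $a$. W.o.p.\ the following hold for all lattice paths of duration $\tau\le\Theta$ starting within distance $\Theta^2$ of the origin.

{\rm(a)} If $\lambda$ is the length of a polygon through the endpoints and at most $\Theta^2(1+\tau)$ other points of the path, the value is at most $\Xi(1+\tau)-\lambda$.

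{\rm(b)} If $\tau\ge\Lambda$, the value is at most $(m+\Lambda^{-1/5})\tau$.
\end{lm}
\begin{proof}
Consider lattice points joined by a path of duration $\tau\le2\Theta^{-2}$ and displacement $x$, so $|x|\le1$. Concatenate $n=\lfloor\min(1/\tau,B/|x|)\rfloor$ translates of this pair and one pair of duration 1 and slope 0. Superadditivity and (I) give $n\E H_1\le C-cn^2|x|^2$, with $C,c$ independent of the constant $B$. For $B$ large we obtain
\begin{equation}\label{mean}
\E H_1\le C\tau-2|x| .
\end{equation}

Let $X$ be a passage time between lattice points, and $W$ the sum of the squared cell weights on its maximal path. Talagrand's convex distance inequality \cite[Theorem 4.1.1]{T}, with these weights as coefficients, gives
\begin{equation}\label{tal}
\Pv\{X\ge y+u,\ W\le w\}\,\Pv\{X\le y\}\le e^{-u^2/4w}.
\end{equation}
In particular, if $W\prec w$ then $|X-\E X|\prec\sqrt w$. To use this for all endpoints at once, move them outwards, in the lattice order, to a sublattice of spacing about $\Theta^{-A}$ for a large constant $A\le1/\ve$. There are polynomially many such pairs, and the resulting errors are $O(\Theta^{C-A})$.

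Each cell contains $\prec1$ jumps. By \eqref{count}, a polygon of length at most $y(1+\tau)$, $y\ge1$, visits
\begin{equation}\label{num}
\prec(1+\tau)y^\theta/S,\qquad\theta=d/(d+1),
\end{equation}
points of size above $S\le1$. Lattice paths have $y\prec\Theta$. So for $H_S$ we have $W\prec(\Theta S^{1/2}+\Theta^{-1/(4\ve)})(1+\tau)$.

Let $s_j=\Theta^{-2\cdot8^j}$ for $j\le k$, where $k$ is chosen in terms of $c_2$, and then $A$ in terms of $k$. Add to the given polygon the collected points with sizes in $(s_j,1]$. Call its new length $\lambda_j$, and put $y_j=1+\lambda_j/(1+\tau)$. Then $y_0\le\dots\le y_k\prec\Theta$.

Cut the path at the vertices of the $j$th polygon and at times that are multiples of $\Theta^{-2}$. There are $\prec\Theta(1+\tau)/s_j$ cuts. Between cuts, $H_{s_{j+1}}$ exceeds the right side of \eqref{mean} by $\prec\Theta^{1/2}s_j^2$, by \eqref{tal}. These errors sum to at most $1+\tau$. The points with sizes in $(s_{j+1},1]$ have total weight $\prec s_k^{-\ve}(1+\tau)y_{j+1}^\theta$, by \eqref{num}. Hence
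\[
\frac{\rm value}{1+\tau}\le Ky_{j+1}^\theta-2y_j\quad(j<k),\qquad\text{where }1\le K\prec s_k^{-\ve}.
\]
If the left side exceeded $\Xi-y_0$, then $\Xi+y_j\le Ky_{j+1}^\theta$ for all $j<k$. Iteration would give $\Xi\le K^{d+1}y_k^{\theta^k}$. This is false for $k$ large and then $\ve$ small. So the value is at most $(1+\tau)(\Xi-y_0)$, which proves (a).

For (b), cut into blocks of duration in $[\Lambda/4,\Lambda/2]$. A block with $H_1<-\Xi(1+\tau)$ satisfies the bound. Otherwise its maximal path has $y_0\le2\Xi$, so its slope is $O(\Xi)$, and $W\prec\Xi\Lambda$ by \eqref{num}. For such slopes, (I), Lemma \ref{lip} and Proposition \ref{apriori} give $\Pv\{H_1\le m\tau+\Lambda^{3/4}\}\ge1/2$. Now \eqref{tal} gives $H_1-m\tau\prec\Lambda^{3/4}$.
\end{proof}

\subsection{Linearization}

Call a pair \emph{admissible} if $\tau_*\le\tau\le\Lambda$ and $|v|\le V_*$. On admissible pairs define
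\[
f=\frac{H_1-R_1}\eta=f_1+\tau\beta(v),\qquad\beta=\frac{b-P}\eta,\qquad F=\frac{|f_1|}{(1+\tau)^2\br v^\gamma}.
\]
On other pairs let $f=f_1=F=0$. By (I) and Lemma \ref{lip}, $\|F\|_p\le C$. The function $\beta$ vanishes to second order at 0, and $D^2\beta$ has $\gamma$-H\"older constant at most 1. Fix a pair as in Proposition \ref{step}. From now on $\Sigma$ refers to the geodesic of $R_M$.

\begin{lm}\label{lin}
$\|H_M-R_M-\eta\Sigma f\|_p\le\eta M^{1/2}$.
\end{lm}
\begin{proof}
Let $\Gamma$ and $\Gamma_0$ be maximizing sequences of heavy points for $H_M$ and $R_M$. Heavy weights are at most $M$. By Lemma \ref{paths}(a) and \eqref{count}, there is $A=A(d)$ such that w.o.p.\ $H_M\le M^A$, and any sequence that leaves the cylinder $|x|\le M^A$ has $H$-value at most $R_M-1$. W.o.p.\ the cylinder contains $\Gamma_0$ and has $M^{O(1)}$ heavy points. Also $\Sigma|f-f_1|\le M^{O(1)}$, by the energy bound in Lemma \ref{wop}(a).

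Let $\mathcal B$ be the event that a heavy point in the cylinder is within time $\tau_*$ of another one or of an endpoint. It depends only on the heavy points and has probability at most $M^{O(1)}\tau_*$. Bound $H_M$ below by cutting the straight segment into admissible pairs, and bound $\Sigma|f_1|$ by a sum over all pairs in the cylinder. Given the heavy points, these bounds have $L^p$ norms $M^{O(1)}$. So $\mathcal B$ contributes at most $M^{O(1)}\eta^4$ to the norm in the lemma.

Off $\mathcal B$, all pairs in the cylinder with $\tau\le\Lambda$ are admissible. Let $Z_1$ be the maximum of $F$ over them. Let $Z_2$ be the maximum of $\min(F,F')$ over two such pairs with disjoint open time intervals. By independence,
\[
\|Z_1\|_p+\|Z_2\|_{2p}\le M^{O(1)/p}.
\]
Along any sequence in the cylinder, $\sum|f_1|\le M^{1/4}Z_1+M^{O(1)}Z_2$. Let $D$ be the smaller of 1 and the gap between the two best $R$-values of sequences in the cylinder. We claim that, with $Y=M^{1/4}Z_1+M^{O(1)}(1+Z_2)$, w.o.p.
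\begin{equation}\label{sand}
\eta\Sigma f\le H_M-R_M\le\eta Y-D\mathbf 1\{\Gamma\ne\Gamma_0\}.
\end{equation}
The first inequality comes from testing with $\Gamma_0$, and is an equality if $\Gamma=\Gamma_0$. For the second we may assume that $\Gamma$ stays in the cylinder.

Consider a piece of $\Gamma$ with $\tau>\Lambda$. Its slope $v$ is at most $M^{O(1)}$. Lemma \ref{paths}(b), normalized at a point of a fine grid near $v$, gives $H_1\le\tau(P(v)+m+o(1))$. Lemma \ref{gain} and Proposition \ref{apriori} give $R_M\ge R_{S_0}\ge\tau(P(v)+m+c)$ w.o.p. So $H_1\le R_M-1$ on this piece, and we replace it by the geodesic of $R_M$. On the other pieces $H_1=R_1+\eta f$.

Let $\Ec$ be the energy of these other pieces. The modified sequence has $R$-value at most $\min(R_M,M^{O(1)}-\Ec)$, while $\eta\sum\tau|\beta|\le C\eta V_*^\gamma\Ec\le\Ec/2$. So either this $R$-value plus $\eta\sum\tau|\beta|$ is at most $R_M-1$, or $\sum\tau|\beta|\le M^{O(1)}$. In both cases \eqref{sand} follows.

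Thus the error in the lemma is at most $2\eta Y\mathbf 1\{D\le2\eta Y\}$. If $D\le y<1$, some heavy point belongs to exactly one of the two best sequences. Given everything else, its weight then lies in an interval of length $2y$. So $\Pv\{D\le y\}\le M^{O(1)}y$, and $\Pv\{D\le2\eta Y\}\le\eta^{1/3}$. By H\"older's inequality,
\[
\|Y\mathbf 1\{D\le2\eta Y\}\|_p\le M^{1/3}+M^{O(1)}\eta^{1/(6p)}\le2M^{1/3}.\qedhere
\]
\end{proof}

\subsection{Averaging}

Put $\Omega=M^{c_1\ve}$, $\ell_0=1$, and $\ell_j=M^{1-(4-j)c_2}$ for $j=1,2,3$. Let $u_j(t)$ be the slope of the $\ell_j$-piece at time $t$. Integrals are over the time interval of the pair, so $\int u_j=Tv$.

\begin{lm}\label{avg}
There is a quadratic polynomial $q$, independent of the pair and with coefficients $\prec\Omega^3$, such that
\begin{equation}\label{target}
\Bigl\|\Sigma f-\int q(u_0)\Bigr\|_p\prec\Omega^3M(1+T/M)^2(\ell_1^{-\ve/2}+|v|)^{2+\gamma}.
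\end{equation}
\end{lm}
\begin{proof}
Call a term \emph{negligible} if its $L^p$ norm is $\prec M^{1-2\ve}(1+T/M)^2$. By Lemma \ref{wop}(a),(d),
\begin{align}
\Sigma(\br{u_0}\wedge V_*)^{\gamma_0}&\prec M+T,\label{m1}\\
\Bigl\|\int|u_j|^{2+\gamma_0}\Bigr\|_p&\prec M(1+T/M)^2(\ell_j^{-\ve/2}+|v|)^{2+\gamma_0}.\label{m2}
\end{align}

\emph{Step 1: truncation.} Cut $\beta$ off smoothly between radii $V_*$ and $2V_*$. This keeps the H\"older bound on $D^2\beta$, up to a constant. By \eqref{m2} and H\"older's inequality, inadmissible pieces contribute a negligible amount to $\int\beta(u_0)$. Let
\[
f^\flat=f_1\mathbf 1\{F\le M^{c_4},\ |\text{slope}|\le M^{c_4},\ \tau\le\log^2\Theta\},
\]
so that $|f^\flat|\le M^{2c_4}$. With $\tilde F=F\wedge M^{1/8}$,
\[
\Sigma|f_1-f^\flat|\prec V_*^\gamma\,\Sigma(F-\tilde F)+M^{-c_4\gamma}\,\Sigma\bigl(\tilde F^3+(\br{u_0}\wedge V_*)^{3\gamma}\bigr).
\]
This is negligible by Lemma \ref{wop}(b) and \eqref{m1}, since $[F-\tilde F]_{2d+1}\le CM^{-1/8}$. It remains to treat $\Sigma f^\flat+\int\beta(u_0)$.

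\emph{Step 2: smoothing in the slope.} For a pair, let $\mathbf f(\gf)$ be the value of $f^\flat$ after applying $\gf$ to the pair and to all points, with the cells kept fixed. Write $\gf=(o,h)$ for the shear $h$ followed by the translation $o$. Then $\mathbf f$ is periodic in $o$. It is a functional with values in $L^2(\text{torus}\times\R^d)$, where the torus has mass 1, and its norm is at most $M^{O(c_4)}$. It is covariant for $(\pi(\gf')\phi)(\gf)=\phi(\gf\gf')$.

Let $\mathcal S$ average over $o$ and convolve in $h$ with $\Omega^dk(\Omega\,\cdot)$, where $k$ is an even Schwartz function with $\hat k=1$ on the unit ball. It commutes with $\pi$. The range of $1-\mathcal S$ lies in the sum of two orthogonal invariant subspaces. The first consists of the functions with mean zero in $o$. There, averaging over the translation in $\gf_{M'}$, $M'\ge1$, multiplies each Fourier mode by at most $1/2$, because the cells have sides at most 1. The second consists of the functions of $h$ alone with frequencies at least $\Omega$. There, averaging over the shear in $\gf_{M'}$ has norm at most $C(M')^{\ve/2}/\Omega$.

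So Theorem \ref{erg}(b) applies to $(1-\mathcal S)\mathbf f$ with $\ell=M^{c_1}$. It gives
\begin{equation}\label{hil}
\E\,|\Sigma(1-\mathcal S)\mathbf f(\tau)|^2\le M^{2-\kappa c_1},\qquad\tau\le M^{1+c_2}.
\end{equation}
Let $\tilde f$ be the value of $\mathcal S\mathbf f$ at the identity. The left side of \eqref{hil} is the integral of $\E|\Sigma(f^\flat-\tilde f)|^2$ over the slope of the pair, averaged over its starting point.

W.o.p.\ the $\ell_1$-skeleton lies in a cylinder with sides $M^{1+2c_2}$, which contains on average $M^{O(c_2)}$ pairs of $\ell_1$-heavy points. In the Mecke formula for these pairs write $dz'=\tau^d\,d\tau\,dh$. Then \eqref{hil} and Cauchy--Schwarz show that the inner $\ell_1$-pieces contribute at most $M^{1-\kappa c_1/2+O(c_2)}$ to $\Sigma(f^\flat-\tilde f)$ in $L^1$. They contribute at most $M^{1+O(c_2)}$ w.o.p., so they are negligible. The first and last pieces contribute $\prec\ell_1M^{2c_4}$. Hence we may replace $f^\flat$ by $\tilde f$.

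On a piece, $\tilde f=\phi(u_0)$, where the random function $\phi$ is an invariant functional. It is obtained by shearing the piece to slope $h$, averaging $f^\flat$ over translations, and convolving in $h$. For $i\le3$,
\begin{equation}\label{phi}
\|D^i\phi(h)\|_p\prec\Omega^3(\br h\wedge V_*)^\gamma,\qquad|D^i\phi|\le C\Omega^3M^{2c_4}.
\end{equation}

\emph{Step 3: Taylor expansion.} The terms $\phi$ in $\ell_1$-pieces shorter than $M^{1/2}$ are negligible, and we drop them. Each other $\ell_1$-piece, of duration $\tau$, contains $\prec\tau$ pieces of level 1. Write $u_0=y+u_1$, and expand $\phi(y+u_1)$ and $\beta(y+u_1)$ to second order in $u_1$.

The remainder for $\beta$ is at most $C|u_1|^{2+\gamma}$. For $\phi$, use \eqref{phi} with $i=3$ when $|u_1|\le1$, and with $i=2$ otherwise. The remainder is at most
\[
\Omega^3X(\br y\wedge V_*)^\gamma|u_1|^{2+\gamma}.
\]
For fixed endpoints of the $\ell_1$-piece, $X$ is a functional with $[X]_p\prec1$ and $X\le CM^{2c_4}$. By Lemma \ref{wop}(b), the sum of $X^2$ in that piece is $\prec\tau$. So the total remainder is
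\[
\prec\Omega^3\Bigl(\int\bigl(|u_1|^{2+\gamma}+|u_1|^{2+3\gamma}\bigr)+\sum(\br{u_0}\wedge V_*)^{2\gamma}|u_1|^{2+\gamma}\Bigr),
\]
where the sum is over the pieces not dropped. Since $\gamma\ll\gamma_0^2$, H\"older's inequality with \eqref{m1} and \eqref{m2} bounds this by the right side of \eqref{target}.

The main terms have the form
\begin{equation}\label{mainterms}
\int\bigl(\psi_0+\psi_1\cdot u_1+\psi_2[u_1]\bigr),
\end{equation}
where each $\psi_i(t)$ is determined invariantly by the $\ell_1$-piece containing $t$. Here the derivatives of $\phi$ are spread uniformly over that piece. By \eqref{m2} we may drop the derivatives of $\beta$ where $|y|>M^{c_4}$. After a further truncation, which w.o.p.\ changes nothing, $|\psi_i|\le B=M^{3c_4}$.

\emph{Step 4: the coefficients become constants.} Suppose $\psi(t)$ is determined invariantly by the $\ell_j$-piece containing $t$, and $|\psi|\le CB(1+\sum_{i<j}|u_i-u_j|)^n$ with $n\le2$. Its integral over a piece has norm $\prec B\ell_j$, by the energy bound in Lemma \ref{wop}(a). There are two consequences.

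(i) For $j\le3$, $\int\psi$ is a constant times $T$, up to a negligible term. This is Lemma \ref{wop}(c) at level $\ell_j$.

(ii) For $j\le2$ and $n+n'\le2$, there is a constant $|\bar\psi|\prec B$ such that $\int(\psi-\bar\psi)u_{j+1}^{\otimes n'}$ is negligible. To see this, apply Lemma \ref{wop}(c) inside each $\ell_{j+1}$-piece, and sum the absolute errors with Lemma \ref{wop}(b). Their total has norm $\prec BM^{-\kappa c_2/2}(M+T)$. This handles the pieces with $|u_{j+1}|\le M^{c_3}$. On the others, \eqref{m2} gains a factor $M^{-c_3\gamma_0}$, which absorbs $B$.

Now (i) handles $\psi_0$ in \eqref{mainterms}. For the other terms write $u_1=(u_1-u_2)+u_2$. The terms that contain only $u_1-u_2$ are handled by (i). By (ii), $\psi_1\cdot u_2$ and $\psi_2[u_2]$ may be replaced by $\bar\psi_1\cdot u_2$ and $\bar\psi_2[u_2]$. The cross term is $\psi\cdot u_2$ with $\psi=2\psi_2(u_1-u_2)$. Write it as $\psi\cdot(u_2-u_3)+\psi\cdot u_3$, and use (i) and (ii). Finally $\int u_j=\int u_0$, and
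\[
\int\bar\psi_2[u_2]=\int\bar\psi_2[u_0]-\int\bar\psi_2[u_0-u_2],
\]
where (i) applies to the last term. This proves \eqref{target} for some quadratic $q$.

To bound its coefficients take $T=M$ and $|v|\le1$. Lemma \ref{wop}(b), \eqref{m1} and \eqref{m2} give $\E\Sigma|f|\prec M$. By shear invariance, $M^{-1}\E\int q(u_0)=q(v)+\operatorname{tr}(A\,D^2q)$ with a matrix $|A|\prec1$ independent of $v$. So this polynomial in $v$ is $\prec\Omega^3$ on the unit ball. That bounds the nonconstant coefficients of $q$, and then the constant one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
By Lemma \ref{lip}, $(R_1^{P+\eta q}-R_1)/\eta=\tau q(v)+f_2$, where $f_2$ is invariant with all norms $\prec\Omega^3(1+\tau)$. W.o.p.\ the skeletons of $R_M^{P+\eta q}$ and $R_M$ both stay in the cylinder of Lemma \ref{lin} and have energy $M^{O(1)}$. So \eqref{sand} holds for these two models, with a variable $Y$ such that $\|Y\|_{2p}\le M^{O(1)}$. The last paragraph of that proof gives
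\[
\Bigl\|R_M^{P+\eta q}-R_M-\eta\int q(u_0)-\eta\Sigma f_2\Bigr\|_p\le\eta M^{1/2}.
\]
By Lemma \ref{wop}(c), $\Sigma f_2-a'T$ is negligible for some constant $|a'|\prec\Omega^3$. Take $P_a=P+\eta(q-a')$ and use Lemmas \ref{lin} and \ref{avg}.
\end{proof}

\section{Proof of the lattice results}\label{s7}

\begin{lm}\label{iterate}
Hypothesis {\rm(I)} at stage $\ell$ implies {\rm(I)} at stage $M\ell$, provided the new function $b'$ stays in the prescribed neighborhood of $g_*$. In the old units, the new domain consists of the points of $U$ at distance more than $3V_*$ from $\partial U$, and $\|b'-b\|_{C^2}\le\eta^{1/2}$ there.
\end{lm}
\begin{proof}
In the new units, durations are divided by $M$, weights are divided by $M^\chi$, and slopes are multiplied by $M^{\ve/2}$. Hessians are unchanged. The new value of $\eta$ is $\eta'=\eta M^{-\gamma\ve/8}$. Put $\eta''=\eta M^{-\gamma\ve/4}=o(\eta')$. Proposition \ref{step} covers all durations needed at the new stage, and in the new units it gives
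\begin{equation}\label{new}
\|H_1-R_1^{P_a}\|_p\le\eta''(1+\tau)^2\br{v-a}^{2+\gamma},\qquad|v-a|\le3M^{\ve/2}.
\end{equation}

Let $|a-a'|\le M^{\ve/2}$. Take expectations in \eqref{new} for $a$ and $a'$, with $\tau=1$. On the ball of radius $\br{a-a'}$ around $a$, the polynomial $P_a-P_{a'}$ is then within $C\eta''\br{a-a'}^{2+\gamma}$ of a constant, namely the difference of the two means of $E^Q$. Hence
\begin{equation}\label{hess}
|D^2P_a-D^2P_{a'}|\le C\eta''\br{a-a'}^\gamma .
\end{equation}
By Lemma \ref{lip} that constant obeys the same bound. So for $|a-a'|\le C$, all coefficients of $P_a-P_{a'}$ around $a$ are $O(\eta'')$. For $|a-a'|>M^{\ve/2}$, \eqref{hess} follows from the old H\"older bound and the coefficient bound in Proposition \ref{step}.

Let $b'=\sum_{a\in\Z^d}\varphi(\cdot-a)P_a$, for a smooth compactly supported partition of unity. Near each $a$, the $C^3$ norm of $b'-P_a$ is $O(\eta'')$. With \eqref{hess} this gives the H\"older bound in (I). With \eqref{new} and Lemma \ref{lip} it gives the $L^p$ bound. The estimate of $b'-b$ follows from the coefficient bound.
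\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The first stage.} At $\ell=1$ no jump has size at most 1, so $R_1^P=\tau(P(v)-\mu^Q_{1,\infty})$. With $Q_*=-\frac12D^2g_*$, take $U=\Theta_0\mathcal O$ and
\[
b(v)=\Theta_0^2g_*(v/\Theta_0)+\mu_{1,\infty}^{Q_*(v/\Theta_0)}.
\]
The H\"older constant of $D^2b$ is $O(\Theta_0^{-\gamma})$, and $R_1^{J_vb}=\tau\Theta_0^2g_*(v/\Theta_0)+O(\tau\Theta_0^{-2})$. By the shape theorem \cite{M} and the exponential moment, $H_1\to\tau\Theta_0^2g_0(v/\Theta_0)$ in $L^p$ as $s\to\infty$, uniformly over the pairs in (I). So (I) holds if $\Theta_0$ is large, $\delta_*=\frac14\Theta_0^{-2-\gamma/4}$, and $s$ is large.

\emph{Iteration.} Index the stages by $k$. We have $\Theta_{k+1}=\Theta_k^{1+\sigma\gamma\ve/8}$, so $\sum\eta_k^{1/2}$ and $\sum\Theta_k^{-1/2}$ are as small as we wish. Hence Lemma \ref{iterate} applies at every stage, and the sets $U_k/\Theta_k$ contain a fixed neighborhood of $\mathcal K$. There $\Theta_k^{-2}b_k(\Theta_k\,\cdot)$ converges in $C^2$ to a function $g_\infty$ with negative definite Hessian, and
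\begin{equation}\label{ginf}
\|b_k-\Theta_k^2g_\infty(\cdot/\Theta_k)\|_{C^2}\le C\eta_k^{1/2}.
\end{equation}

\emph{Convergence.} Fix $a$ in this neighborhood and finitely many pairs $(z_n,z_n')$. Use the first stage at which $n$ lattice steps take a time $T\le1/M$. Then $T\ge M^{-2}$ for large $n$, and $\Theta\to\infty$ with $n$. Normalize at $\Theta a$. By (I), Lemma \ref{lip} and \eqref{ginf}, with $Q=-\frac12D^2g_\infty(a)$,
\[
\bigl\|H_1-\tau b(v)-E^Q\bigr\|_p\le C\eta^{1/2}=o(T^\chi).
\]
By \eqref{ginf} we may replace $b$ here by the rescaled $g_\infty$.

We next remove the cutoff at size 1. In $E^Q$ this changes nothing with probability $1-O(T)$, by Corollary \ref{sk}(c). For the lattice, put $\vartheta=(2d+1)/(2d+2)$. With probability tending to one, the relevant time window has no heavy point with $|x|\le M^{1/(2d)}$, and no heavy point of weight above $|x|^\vartheta$. A path that collects heavy points then gives a polygon through them of length $\lambda\ge M^{1/(2d)}/2$. By \eqref{count}, the number of these points with weight above $y$ is $\prec1+\lambda^{d/(d+1)}/y$, so their total weight is $\prec\lambda^\vartheta$. By Lemma \ref{paths}(a), the normalized weight of the path is at most $2\Xi-\lambda/2$, which tends to $-\infty$. Since $H_1$ is tight, $H_\infty=H_1$ with probability tending to one.

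Return to lattice units, and let $\tau,v$ be the duration and slope of $(z_n,z_n')$. We have shown that
\[
G(z_n,z_n')=\tau g_\infty(v)+E_n+o(n^\chi)\quad\text{in probability}.
\]
Here $E_n$ is the gain, minus its time constant times $\tau$, of the Poisson model with energy $Q$ and jump measure \eqref{jumps}. In particular $g=g_\infty$ near $\mathcal K$, which is (a).

The substitution $x=B\tilde x$, $w=c_a\tilde w$ turns this Poisson model into \eqref{Ldef}, because $B^TQB=c_aI$ and $\varpi\det B=c_a^\alpha$. By dilation and Theorem \ref{limit}, the variables $E_n/(c_an^\chi)$ converge jointly to $\Lc(z,z')+|x'-x|^2/(t'-t)$. The integer parts can be ignored: the estimates above hold for real endpoints, and rounding changes $H_\infty$ by at most the weights of the two end cells. Taylor expansion of $g$ at $a$ now gives (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
For $d=1$, the exponential law and the geometric law on $\{0,1,\dots\}$ are infinitely divisible. Their shape functions are $\E\omega^0+2\sqrt{a(1-a)\operatorname{Var}\omega^0}$ \cite{J}. Take $g_*=g_0$.

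For general $d$, use the usual coordinates of $\Z^{d+1}$. View Poisson$(q)$ weights as the counts, in unit cubes, of a Poisson process of intensity $q$. Every increasing chain of points lies on a lattice path. Conversely, list the points on a lattice path in order, and delete each one whose cube shares a coordinate with the cube of its predecessor. What remains is a chain.

If $2k$ points are deleted from a path of $n\ge k$ steps, the path contains $k$ disjoint pairs of this kind. The expected number of such configurations is at most $(Cq^2(n/k)^{2d+1})^k$. So the number of deleted points is $O(nq^{2/(2d+1)})$ with probability tending to one, and $q^{2/(2d+1)}=o(q^{1/(d+1)})$.

By \cite{BW}, the longest chain in a box containing on average $N$ points has length $(c_d+o(1))N^{1/(d+1)}$, with $0<c_d<\infty$. Hence, as $q\to0$, the shape function $g_0$ of the background converges to
\[
g_*(a)=c_d\bigl(a_1\cdots a_d\,(1-a_1-\dots-a_d)\bigr)^{1/(d+1)}.
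\]
By concavity the convergence is locally uniform in the interior of $\Delta$. There $g_*$ is smooth with negative definite Hessian, so Theorem \ref{main} applies.
\end{proof}

\end{document}
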